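\documentclass[11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\idim}{\operatorname{id}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\K}{\mathbf{k}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\calk}{\mathrm{Calk}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{conj}[lem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

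\begin{document}

\title{Residues and the failure of Gorenstein symmetry for Noetherian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A square matrix with a one-sided inverse is invertible. An operator on an infinite-dimensional space need not be, and the discrepancy is a residue in the sense of Tate. We show that such a residue decides whether a one-dimensional Noetherian order of self-injective dimension one on the right has finite self-injective dimension on the left, and we construct orders whose residue is nonzero. As a consequence, the Gorenstein symmetry conjecture is false for Noetherian rings: over every field there is a left and right Noetherian algebra whose self-injective dimension is one on the right and infinite on the left. This algebra is fully bounded and satisfies the Auslander condition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

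\subsection{Gorenstein symmetry}

In this paper, \emph{Noetherian} always means left and right Noetherian. A Noetherian ring $A$ has two self-injective dimensions, $\idim(A_A)$ and $\idim({}_AA)$, and it is called \emph{Gorenstein} if both are finite. In that case $\mathrm{RHom}(-,A)$ is a duality between the bounded derived categories of finitely generated right and left modules, which is the ring-theoretic counterpart of Poincar\'e duality. Zaks proved in 1969 that the two dimensions are equal when both are finite \cite{Zaks}. His result leaves open whether one of the two finiteness conditions is enough.

\begin{conj}[Gorenstein symmetry]\label{conj: gsc}
A Noetherian ring of finite self-injective dimension on one side has finite self-injective dimension on the other side.
\end{conj}

See \cite{CET} for the question in this generality, and the list of conjectures in \cite{ARS} for the special case of Artin algebras. We show that Conjecture \ref{conj: gsc} is false.

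\begin{thm}\label{thm: main}
Let $\K$ be a field and $d\ge 1$ an integer. There is a Noetherian $\K$-algebra $A$ with
\[
\idim(A_A)=d,\qquad \idim({}_AA)=\infty .
\]
For $d=1$, one can choose $A$ to be fully bounded of classical Krull dimension one and to satisfy the Auslander condition.
\end{thm}

Here the \emph{Auslander condition} asks that the $j$-th term of the minimal injective resolution of $A_A$ have flat dimension at most $j$, for every $j\ge0$. This condition is left-right symmetric \cite{FGR}.

The range of $d$ is optimal, because a Noetherian ring that is self-injective on one side is quasi-Frobenius. Moreover, the case $d=1$ cannot occur among Artin algebras, for two separate reasons. An Artin algebra of self-injective dimension at most one on one side is Gorenstein, by Bongartz's theorem on partial tilting modules \cite{Bongartz}. An Artin algebra which satisfies the Auslander condition and has finite self-injective dimension on one side is Gorenstein, by a theorem of Auslander and Reiten \cite{AR94}. Theorem \ref{thm: main} shows that neither statement extends to Noetherian rings, even when both hypotheses hold.

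\begin{rem}
Our rings are not Artinian, and we do not decide the conjecture for Artin algebras. The obstruction used below needs infinitely many simple modules; see Corollary \ref{cor: positive}.
\end{rem}

\subsection{The residue}

The residue defined below has an analogue in Gao's work \cite{Gao} on Efimov's categorical formal punctured neighborhood of infinity \cite{Efimov}. A smooth Calabi--Yau category need not satisfy Poincar\'e duality. Gao shows that a duality appears at infinity, that is, after operators of finite rank are set to zero, and that it is given by a residue modeled on Tate's trace \cite{Tate}. We consider a similar residue for the duality of a ring, at the level of Grothendieck groups. No theorem of \cite{Gao} or \cite{Efimov} is needed in the proofs.

Let $A$ be a \emph{one-dimensional order} (Definition \ref{def: order}), with ring of fractions $Q$. The bimodule $\partial A=Q/A$ plays the role of the boundary. The functor $\Hom_A(-,\partial A)$ defines a linear map $\nu_A$ from the $\QQ$-vector space spanned by the simple right modules to the one spanned by the simple left modules. We say that $A$ satisfies \emph{duality at infinity} if $\nu_A$ has an inverse $\mu$ modulo maps of finite rank. We then define
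\begin{equation}\label{intro res}
\res(A)=\tr(1-\mu\nu_A)-\tr(1-\nu_A\mu).
\end{equation}
In dimension one, this number is the whole obstruction to symmetry.

\begin{thm}\label{thm: criterion}
Let $A$ be a one-dimensional order with $\idim(A_A)\le1$. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\idim({}_AA)<\infty$;
\item $\idim({}_AA)\le 1$;
\item $A$ satisfies duality at infinity and $\res(A)=0$.
\end{enumerate}
\end{thm}

To disprove Conjecture \ref{conj: gsc} it is therefore enough to make $\nu_A$ behave like a one-sided shift. The difficulty is to do so while keeping the ring Noetherian on both sides.

\begin{thm}\label{thm: example}
Let $\K$ be a field and $m\ge1$. There is a $\K$-algebra $A$ which is a one-dimensional order, has $\idim(A_A)=1$, satisfies duality at infinity, and has $\res(A)=m$. It has a cyclic left module $N$ such that $\Ext^n_{A^{\op}}(N,A)$ has length $m$ for every $n\ge1$.
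\end{thm}

The ring is a truncated skew polynomial ring $R[x;\alpha]/(x^2)$. The coefficient ring $R$ is a hereditary Noetherian domain whose center has a prime $\pi_i$ for each $i\in\Z$. There is one simple $R$-module over $\pi_i$ for $i<0$, and there are two for $i\ge0$. The endomorphism $\alpha$ shifts the index $i$ by $m$. It is injective but not surjective, and $R$ is finitely generated over its image on both sides.

\subsection{Relation to earlier work}

The known positive results on Conjecture \ref{conj: gsc} impose some further finiteness. The most general ones assume finiteness of a finitistic dimension; see \cite{AR91} for Artin algebras and \cite{KKS} for Noetherian rings. A recent case is that of centralizer matrix algebras \cite{CX}. A counterexample to a neighboring problem, the Auslander--Reiten conjecture, was given recently in \cite{OAI}; it is not used here. We know of no earlier counterexample to Conjecture \ref{conj: gsc}.

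Our ring is a trivial extension of $R$ by a bimodule. The self-injective dimensions of trivial extensions were studied by Fossum, Griffith and Reiten \cite{FGR}, and general formulas are due to Minamoto and Yamaura \cite{MY}. Those formulas suggest looking for a bimodule whose tensor functor is fully faithful without being an equivalence. Proposition \ref{prop: coinduced} is an elementary instance of their criterion. The arguments of \S\ref{section: orders} are variations on standard biduality arguments.

The ring $R$ is obtained by forming infinitely many idealizers in the sense of Robson \cite{Robson}. Hereditary Noetherian prime rings with infinitely many idempotent ideals were first constructed by Stafford and Warfield \cite{SW}. Our model combines K\"othe's infinite tensor products of quaternion algebras \cite{Kothe} with Nagata's method of localizing in infinitely many variables \cite{Nagata}. The new ingredient is to place the idealizers along a half-line, so that $R$ is isomorphic to a proper finite overring of itself.

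\subsection*{Overview of the paper}

Section \ref{section: orders} develops the one-sided duality of a one-dimensional order. Section \ref{section: residue} defines the residue and proves Theorem \ref{thm: criterion}. The hereditary ring $R$ is constructed in \S\ref{section: hereditary}. In \S\ref{section: example} we compute the residue of its trivial extension, confirm the result with an explicit resolution, and prove Theorems \ref{thm: example} and \ref{thm: main}.

\section{Homological algebra of one-dimensional orders}\label{section: orders}

This section determines how much duality survives when the self-injective dimension is bounded on one side only. We write $\Hom_A$, $\Ext_A$ for right modules and $\Hom_{A^{\op}}$, $\Ext_{A^{\op}}$ for left modules.

\subsection{Orders and their boundaries}

\begin{defn}\label{def: order}
A \emph{one-dimensional order} is a Noetherian ring $A$ with a multiplicative set $\mathcal C$ of non-zero-divisors such that:
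\begin{enumerate}[label=(\roman*)]
\item $\mathcal C$ is a left and right Ore set, and the ring of fractions $Q$ is self-injective on both sides;
\item a finitely generated left or right $A$-module is $\mathcal C$-torsion if and only if it has finite length.
\end{enumerate}
The \emph{boundary} of $A$ is the bimodule $\partial A=Q/A$. For a right module $M$ and a left module $N$ of finite length, we put
\begin{equation}
M^\vee=\Hom_A(M,\partial A),\qquad N^\vee=\Hom_{A^{\op}}(N,\partial A).
\end{equation}
These are a left and a right module respectively.
\end{defn}

\begin{lem}\label{lem: basic}
Let $A$ be a one-dimensional order and $M$ a finitely generated right module.
\begin{enumerate}[label=(\roman*)]
\item The right module $Q$ is flat and injective.
\item For $n\ge1$, the left module $\Ext^n_A(M,A)$ has finite length.
\item If $M$ has finite length, then $\Hom_A(M,A)=0$ and $\Ext^1_A(M,A)\cong M^\vee$.
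\end{enumerate}
The same statements hold with left and right exchanged.
\end{lem}

\begin{proof}
An Ore localization is flat on both sides. Hence $\Hom_A(-,Q)=\Hom_Q(-\otimes_AQ,Q)$ is exact, which gives (i). Resolve $M$ by finitely generated projectives. This shows that $\Ext^n_A(M,A)$ is finitely generated and that
\[
Q\otimes_A\Ext^n_A(M,A)\cong\Ext^n_A(M,Q)=0\qquad(n\ge1),
\]
which gives (ii). If $M$ has finite length, then $\Hom_A(M,Q)=0$, and (iii) follows from the exact sequence
\begin{equation}\label{boundary sequence}
0\to A\to Q\to\partial A\to0.\qedhere
\end{equation}
\end{proof}

\subsection{One-sided duality}

In this subsection $A$ is a one-dimensional order with $\idim(A_A)\le1$. By \eqref{boundary sequence}, $\partial A$ is then injective as a right module. So $M\mapsto M^\vee$ is an exact functor from right modules of finite length to left modules of finite length.

\begin{lem}\label{lem: bidual}
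Let $N$ be a finitely generated left module. Then $\Ext^n_{A^{\op}}(N,A)^\vee=0$ for $n\ge2$. If $N$ has finite length, then $(N^\vee)^\vee\cong N$.
\end{lem}

\begin{proof}
Let $P_\bullet\to N$ be a resolution by finitely generated projectives. There is an isomorphism of complexes of left modules
\[
\partial A\otimes_AP_\bullet\cong\Hom_A\bigl(\Hom_{A^{\op}}(P_\bullet,A),\partial A\bigr).
\]
Since $\partial A$ is injective on the right, taking homology gives
\[
\Tor^A_n(\partial A,N)\cong\Ext^n_{A^{\op}}(N,A)^\vee\qquad(n\ge1).
\]
By \eqref{boundary sequence} and flatness of $Q$, the left side vanishes for $n\ge2$ and equals $\ker(N\to Q\otimes_AN)$ for $n=1$. If $N$ has finite length, this kernel is $N$, and $\Ext^1_{A^{\op}}(N,A)\cong N^\vee$ by Lemma \ref{lem: basic}.
\end{proof}

\begin{defn}
A simple right module $S$ is \emph{invisible} if $S^\vee=0$, and \emph{visible} otherwise.
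\end{defn}

By Lemma \ref{lem: basic}(iii) and the bound on $\idim(A_A)$, an invisible module satisfies $\Ext^n_A(S,A)=0$ for all $n\ge0$.

\begin{prop}\label{prop: bijection}
The assignment $S\mapsto S^\vee$ is a bijection from the isomorphism classes of visible simple right modules to the isomorphism classes of simple left modules.
\end{prop}

\begin{proof}
Let $N$ be a simple left module. By Lemma \ref{lem: bidual} and exactness, the lengths of the duals of the composition factors of $N^\vee$ add up to one. So $N^\vee$ has exactly one visible composition factor $S(N)$, and $S(N)^\vee\cong N$.

Now let $S$ be visible, and let $N$ be any simple submodule of $S^\vee$. The evaluation pairing $N\times S\to\partial A$ gives a nonzero homomorphism $S\to N^\vee$. Thus $S$ is a visible composition factor of $N^\vee$, and $S\cong S(N)$. It follows that $S^\vee\cong N$, and that $S\mapsto S^\vee$ and $N\mapsto S(N)$ are mutually inverse.
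\end{proof}

\begin{prop}\label{prop: invisible}
If $A$ has no invisible simple module, then $\idim({}_AA)\le1$. If it has one, then $\idim({}_AA)=\infty$.
\end{prop}

\begin{proof}
Suppose every simple right module is visible. By exactness, $M^\vee\ne0$ for every nonzero right module $M$ of finite length. Lemmas \ref{lem: basic} and \ref{lem: bidual} then give $\Ext^2_{A^{\op}}(N,A)=0$ for every finitely generated $N$. Baer's criterion yields $\idim({}_AA)\le1$.

Suppose $S$ is invisible. Choose a resolution $P_\bullet\to S$ by finitely generated projectives, and put $P^j=\Hom_A(P_j,A)$. The complex $0\to P^0\to P^1\to\cdots$ is exact. So for $j\ge1$ the module $N_j=\coker(P^{j-1}\to P^j)$ has the projective resolution
\[
0\to P^0\to\cdots\to P^j\to N_j\to0.
\]
Dualizing again gives $\Ext^j_{A^{\op}}(N_j,A)\cong\coker(P_1\to P_0)=S\ne0$ for every $j\ge1$.
\end{proof}

\section{The residue}\label{section: residue}

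We now express the defect found in \S\ref{section: orders} as a residue.

\subsection{The Calkin category}

Let $\calk$ be the category of $\QQ$-vector spaces and linear maps modulo maps of finite rank. It is the underived version of the category of Calkin complexes used in \cite{Efimov,Gao}. Suppose that $\nu\colon V\to V'$ is an isomorphism in $\calk$, and let $\mu\colon V'\to V$ represent its inverse. Then $1-\mu\nu$ and $1-\nu\mu$ have finite rank, and we set
\begin{equation}\label{residue of a map}
\res(\nu)=\tr_V(1-\mu\nu)-\tr_{V'}(1-\nu\mu).
\end{equation}
For $V=V'$ this is the trace of the commutator $[\nu,\mu]$. Up to sign, that is the expression by which Tate \cite{Tate} computes the residue of a logarithmic differential. We recall its standard properties.

\begin{lem}\label{lem: index}
A linear map $\nu$ is an isomorphism in $\calk$ if and only if its kernel and cokernel are finite-dimensional. In that case $\res(\nu)$ does not depend on $\mu$, and
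\[
\res(\nu)=\dim\ker\nu-\dim\coker\nu .
\]
\end{lem}

\begin{proof}
If $\mu$ exists, then $\ker\nu$ lies in the image of $1-\mu\nu$, and that image is finite-dimensional. Likewise the image of $1-\nu\mu$ surjects onto $\coker\nu$. Conversely, choose complements of the kernel and the image of $\nu$. Let $\mu$ invert $\nu$ on its image and vanish on the complement of the image. Then $1-\mu\nu$ and $1-\nu\mu$ are projections of ranks $\dim\ker\nu$ and $\dim\coker\nu$. Any other choice of $\mu$ differs from this one by a map $\phi$ of finite rank, and $\tr(\phi\nu)=\tr(\nu\phi)$.
\end{proof}

\subsection{The residue of an order}

\begin{defn}\label{def: residue}
Let $A$ be a one-dimensional order. Let $V_A$ and $V_A'$ be the Grothendieck groups of right and of left modules of finite length, tensored with $\QQ$. Define
\[
\nu_A\colon V_A\to V_A',\qquad [S]\mapsto[S^\vee]\quad\text{for $S$ simple}.
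\]
We say that $A$ satisfies \emph{duality at infinity} if $\nu_A$ is an isomorphism in $\calk$, and we then put $\res(A)=\res(\nu_A)$.
\end{defn}

\begin{prop}\label{prop: residue counts}
Let $A$ be a one-dimensional order with $\idim(A_A)\le1$. Then $A$ satisfies duality at infinity if and only if it has finitely many invisible simple modules up to isomorphism. In that case $\res(A)$ is their number.
\end{prop}

\begin{proof}
By Proposition \ref{prop: bijection}, $\nu_A$ is surjective, and the classes of the invisible simple modules form a basis of its kernel. Now apply Lemma \ref{lem: index}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: criterion}]
By Proposition \ref{prop: residue counts}, condition (iii) says that there is no invisible simple module. By Proposition \ref{prop: invisible}, so does each of (i) and (ii).
\end{proof}

The criterion shows where a counterexample cannot be found.

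\begin{cor}\label{cor: positive}
Let $A$ be a one-dimensional order with $\idim(A_A)\le1$. If $A$ is semilocal, or is finitely generated as a module over its center, then $A$ is Gorenstein.
\end{cor}

\begin{proof}
In the first case $V_A$ and $V_A'$ have the same finite dimension, so $\res(A)=0$. In the second case every simple module is killed by a maximal ideal $\mathfrak m$ of the center, and so is its dual. Thus $\nu_A$ is a direct sum of maps indexed by $\mathfrak m$. Each of them is a surjection between spaces of the same finite dimension, because $A/\mathfrak mA$ is a finite-dimensional algebra over a field. Hence $\nu_A$ is bijective. In both cases Theorem \ref{thm: criterion} applies.
\end{proof}

\section{A hereditary ring isomorphic to a proper finite overring}\label{section: hereditary}

Fix a field $\K$ of any characteristic. We construct hereditary Noetherian domains $R_n$, $n\in\Z$, which form a strictly increasing chain and are all isomorphic.

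\subsection{An infinite tensor product}

Let $H$ be the skew polynomial ring over $\K[u,v]$ in one variable $y$, with
\[
yu=vy,\qquad yv=uy .
\]
The elements $a=u+v$, $b=uv$, $c=y^2$ are central and algebraically independent, and $H$ is free over $\K[a,b,c]$ with basis $1,u,y,uy$. Put
\[
\pi=c-1,\qquad \delta=(u-v)^2=a^2-4b,\qquad w=(u-v)(y-1).
\]
Since $(y-1)(u-v)=-(u-v)(y+1)$, we have
\begin{equation}\label{w squared}
w^2=-\delta\pi .
\end{equation}

Regard $F=\K(a,b)$ as a $\K[a,b,c]$-algebra through $c\mapsto1$. The field $\K(u,v)$ is a Galois extension of $F$ of degree two. Let $u,v$ act on it by multiplication, and let $y$ act by the nontrivial automorphism. By Galois theory this gives an isomorphism
\begin{equation}\label{splitting}
F\otimes_{\K[a,b,c]}H\cong\End_F\bigl(\K(u,v)\bigr)\cong M_2(F),\qquad w\mapsto-\delta e_{12}.
\end{equation}
Here we use the basis $(1,u)$, and $e_{12}$ is a matrix unit. The formula for $w$ holds because $w$ kills $1$ and sends $u$ to $-\delta$.

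For each $i\in\Z$ take a copy $H_i$ of $H$, with elements $u_i,v_i,y_i,\pi_i$, and so on. Define
\[
\Lambda^\circ=\bigotimes_{i\in\Z}H_i,\qquad Z^\circ=\K[a_i,b_i,c_i: i\in\Z],
\]
where the infinite tensor product over $\K$ is the union of the finite ones. The $\pi_i$ are pairwise non-associate primes of the factorial ring $Z^\circ$. Let $\Sigma\subset Z^\circ$ be the multiplicative set of elements divisible by none of them. Let $K$ be the field of fractions of $Z^\circ$, and put
\begin{equation}
Z=\Sigma^{-1}Z^\circ,\qquad\Lambda=\Sigma^{-1}\Lambda^\circ,\qquad D=K\otimes_{Z^\circ}\Lambda^\circ .
\end{equation}
Every nonzero element of $Z$ is a unit times a finite product of the $\pi_i$. Each $\delta_i$ is a unit of $Z$, so $w_i^2$ is a unit of $Z$ times $\pi_i$.

A matrix over a division ring $\Delta$ is called \emph{scalar} if it lies in $\Delta\cdot1$.

\begin{lem}\label{lem: Lambda}
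\begin{enumerate}[label=(\roman*)]
\item The ring $D$ is a division ring containing $\Lambda$.
\item For each $i$, the ring $K_i=Z/\pi_iZ$ is the field of fractions of $Z^\circ/\pi_iZ^\circ$.
\item For each $i$ there are a division ring $\Delta_i$ and a surjective homomorphism
\[
\rho_i\colon\Lambda\to M_2(\Delta_i)
\]
with kernel $\pi_i\Lambda$. It sends $w_i$ to $-\delta_ie_{12}$, and it sends $Z$ and all $H_j$ with $j\ne i$ to scalar matrices.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The ring $\Lambda^\circ$ is free over the domain $\K[u_i,v_i:i\in\Z]$ on the monomials in the commuting variables $y_i$. Comparing leading terms shows that it is a domain, and hence so are its central localizations $\Lambda\subset D$. The ring $D$ is the union of the finite-dimensional $K$-subalgebras generated by finitely many $H_i$. So it is a division ring.

(ii) Identify $Z^\circ/\pi_iZ^\circ$ with the polynomial ring in the variables other than $c_i$, and let $f$ be a nonzero element of it. Then $f+\pi_i$ is not divisible by $\pi_i$. It is not divisible by $\pi_j$ for $j\ne i$ either, since after setting $c_j=1$ it is still monic of degree one in $c_i$. So $f$ is the image of an element of $\Sigma$. Conversely, the elements of $\Sigma$ have nonzero images.

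(iii) Let $\Lambda^{(i)}=\bigotimes_{j\ne i}H_j$ and $Z^{(i)}=\K[a_j,b_j,c_j:j\ne i]$, and put
\[
\Delta_i=K_i\otimes_{Z^{(i)}}\Lambda^{(i)}.
\]
By (ii), this is the localization of the domain $\Lambda^{(i)}[a_i,b_i]$ at the nonzero elements of its central subring $Z^{(i)}[a_i,b_i]$. It is a union of finite-dimensional $K_i$-algebras, so it is a division ring. The field $K_i$ contains $\K(a_i,b_i)$, and \eqref{splitting} gives
\[
\Lambda/\pi_i\Lambda=\bigl(K_i\otimes_{\K[a_i,b_i,c_i]}H_i\bigr)\otimes_{K_i}\Delta_i\cong M_2(K_i)\otimes_{K_i}\Delta_i=M_2(\Delta_i).
\]
The remaining assertions can be read off from this identification.
\end{proof}

Two consequences will be used repeatedly. An element of $\Lambda^\circ$ involves only finitely many factors $H_j$, so
\begin{equation}\label{almost scalar}
\text{for each $s\in\Lambda$, the matrix $\rho_i(s)$ is scalar for all but finitely many $i$.}
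\end{equation}
Also, by \eqref{w squared},
\begin{equation}\label{other primes}
\text{for $j\ne i$, the matrices $\rho_j(\pi_i)$ and $\rho_j(w_i)$ are invertible and scalar.}
\end{equation}

Let $\sigma$ be the automorphism of $\Lambda^\circ$ which identifies each $H_i$ with $H_{i+1}$. It preserves $Z^\circ$ and $\Sigma$, so it extends to automorphisms of $Z$, $\Lambda$ and $D$. It carries $\rho_i$ to $\rho_{i+1}$, because the same splitting \eqref{splitting} was used for every $i$.

\subsection{Orders that are triangular along a half-line}

Write $T_2(\Delta)\subset M_2(\Delta)$ for the ring of upper triangular matrices.

\begin{defn}
For $n\in\Z$, let
\begin{equation}
R_n=\{s\in\Lambda:\rho_i(s)\in T_2(\Delta_i)\text{ for all }i\ge n\}.
\end{equation}
\end{defn}

This is a $Z$-subalgebra of $\Lambda$ containing every $w_i$, and
\begin{equation}\label{shift}
R_n\subset R_{n+1}=\sigma(R_n).
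\end{equation}

\begin{lem}\label{lem: local structure}
\begin{enumerate}[label=(\roman*)]
\item Every element of $D$ has the form $rz^{-1}$ with $r\in R_n$ and $0\ne z\in Z$.
\item For $i<n$, the map $\rho_i$ induces $R_n/\pi_iR_n\cong M_2(\Delta_i)$.
\item For $i\ge n$, we have $\rho_i(R_n)=T_2(\Delta_i)$ and $w_iR_n=R_nw_i$. The diagonal entries of $\rho_i$ induce $R_n/w_iR_n\cong\Delta_i\times\Delta_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s\in\Lambda$. By \eqref{almost scalar}, there are only finitely many $j$ for which $\rho_j(s)$ is not upper triangular. Multiplying $s$ by the product of the corresponding $\pi_j$ gives an element of $R_n$. This proves (i).

Now fix $i$, and omit $\pi_i$ from that product. What remains is invertible in the field $Z/\pi_iZ$. So there is $z\in Z$ with $z\equiv1\bmod\pi_i$ such that $\rho_j(zs)$ is upper triangular for all $j\ne i$. It follows that $\rho_i(R_n)=M_2(\Delta_i)$ for $i<n$, and $\rho_i(R_n)=T_2(\Delta_i)$ for $i\ge n$.

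Let $i<n$. If $s\in\Lambda$ and $\pi_is\in R_n$, then $s\in R_n$ by \eqref{other primes}. Hence the kernel of $\rho_i$ on $R_n$ is $\pi_iR_n$, which proves (ii).

Let $i\ge n$, and let $I$ be the kernel of the surjection $R_n\to\Delta_i\times\Delta_i$. It contains $w_i$. If $r\in I$, then $\rho_i(r)\in\Delta_ie_{12}$, so $\rho_i(w_ir)=0$ and $w_ir\in\pi_i\Lambda=w_i^2\Lambda$. As $\Lambda$ is a domain, $r=w_is$ for some $s\in\Lambda$. The $(1,1)$ entry of $\rho_i(r)=-\delta_ie_{12}\rho_i(s)$ is zero, so the $(2,1)$ entry of $\rho_i(s)$ is zero. For $j\ge n$ with $j\ne i$, the matrix $\rho_j(s)$ is upper triangular by \eqref{other primes}. Thus $s\in R_n$, and $I=w_iR_n$.

In the same way, $rw_i\in\Lambda w_i^2$ gives $r=s'w_i$ with $s'\in\Lambda$. The vanishing of the $(2,2)$ entry of $\rho_i(r)$, together with \eqref{other primes}, shows that $s'\in R_n$. So $I=R_nw_i$.
\end{proof}

\begin{prop}\label{prop: hereditary}
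The ring $R_n$ is a Noetherian domain, hereditary on both sides. Every nonzero one-sided ideal contains a nonzero element of $Z$ and has a quotient of finite length. Up to isomorphism, the simple right modules are the following:
\begin{enumerate}[label=(\roman*)]
\item for each $i<n$, the simple module $U_i$ of $M_2(\Delta_i)$;
\item for each $i\ge n$, the two modules $S_i^1$ and $S_i^2$ on which $R_n$ acts through the first and the second diagonal entry of $\rho_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\varpi_i=\pi_i$ for $i<n$ and $\varpi_i=w_i$ for $i\ge n$. By Lemma \ref{lem: local structure}, $\varpi_iR_n=R_n\varpi_i$, and $R_n/\varpi_iR_n$ is a semisimple Artinian ring. By \eqref{w squared}, every nonzero $z\in Z$ is a unit of $Z$ times a product of elements $\varpi_i$. Since $R_n$ is a domain, the right module $R_n/zR_n$ has a finite filtration with quotients $R_n/\varpi_iR_n$. In particular it has finite length.

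Let $r$ be a nonzero element of a right ideal $I$. By Lemma \ref{lem: local structure}(i), $r^{-1}=r'z^{-1}$ with $r'\in R_n$ and $0\ne z\in Z$. Then $z=rr'\in I$, so $R_n/I$ has finite length. Hence $R_n$ is right Noetherian. As $R_n$ is not a division ring, its maximal right ideals are nonzero. So every simple right module is a direct summand of some $R_n/\varpi_iR_n$, which gives the list.

The module $R_n/\varpi_iR_n$ has projective dimension at most one. The same therefore holds for all simple modules, all modules of finite length, and all cyclic modules. Thus $R_n$ is right hereditary. The argument on the left is identical.
\end{proof}

\begin{lem}\label{lem: overring}
Let $m\ge1$. Then $R_m$ is finitely generated and projective as a left and as a right $R_0$-module. Left multiplication gives an isomorphism $R_m\cong\Hom_{R_0}(R_m,R_m)$.
\end{lem}

\begin{proof}
Multiplication by the central element $\pi_0\pi_1\cdots\pi_{m-1}$ identifies $R_m$ with a two-sided ideal of $R_0$. The first claim now follows from Proposition \ref{prop: hereditary}. Let $f\colon R_m\to R_m$ be a map of right $R_0$-modules, and let $s\in R_m$. Choose $0\ne z\in Z$ with $sz\in R_0$. Then $f(s)z=f(sz)=f(1)sz$, so $f(s)=f(1)s$.
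\end{proof}

\section{The counterexample}\label{section: example}

Fix $m\ge1$ and write
\[
R=R_0,\qquad R'=R_m,\qquad\theta=\sigma^m .
\]
By \eqref{shift}, $R\subset R'$, and $\theta$ restricts to an isomorphism $R\to R'$.

\subsection{The ring and its right self-injective dimension}

Let $Q=D\oplus xD$ be the ring with $x^2=0$ and $dx=x\theta(d)$ for $d\in D$. Explicitly,
\begin{equation}\label{product}
(d+xe)(d'+xe')=dd'+x\bigl(\theta(d)e'+ed'\bigr).
\end{equation}
Define
\begin{equation}\label{the ring}
A=R\oplus xR'\subset Q.
\end{equation}
This is a subring by \eqref{product}. Since $xR'=Rx$, it is the ring $R[x;\alpha]/(x^2)$ of the introduction, with $xr=\alpha(r)x$ and $\alpha=\theta^{-1}|_R$.

\begin{lem}\label{lem: A is an order}
The ring $A$, with the set $\mathcal C=Z\setminus\{0\}$, is a one-dimensional order with ring of fractions $Q$. Its simple modules are the simple $R$-modules, with $xR'$ acting by zero.
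\end{lem}

\begin{proof}
As a left $R$-module, $A=R\oplus Rx$ is free of rank two. As a right $R$-module, $A\cong R\oplus R'$ is finitely generated by Lemma \ref{lem: overring}. Hence $A$ is Noetherian.

The elements of $\mathcal C$ are invertible in $Q$. For $q=d+xe$ and $z\in\mathcal C$ we have $qz=dz+xez$ and $zq=zd+x\theta(z)e$. By Lemma \ref{lem: local structure}(i), and because $\theta(\mathcal C)=\mathcal C$, we can choose $z$ so that both lie in $A$. Thus $\mathcal C$ is a left and right Ore set with ring of fractions $Q$.

The only one-sided ideals of $Q$ are $0$, $xD=Dx$ and $Q$. A homomorphism of right or of left modules $xD\to Q$ sends $x$ into $xD$, so it is multiplication by an element of $D$. By Baer's criterion, $Q$ is self-injective on both sides.

The ideal $xR'$ has square zero, which gives the statement on simple modules. These are $\mathcal C$-torsion, hence so are all modules of finite length. Conversely, a finitely generated torsion $A$-module is a finitely generated torsion $R$-module, and it has finite length by Proposition \ref{prop: hereditary}.
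\end{proof}

\begin{prop}\label{prop: coinduced}
There is an isomorphism of right $A$-modules $A\cong\Hom_R(A,R')$. Consequently, for every right $A$-module $M$ and all $n$,
\begin{equation}\label{ext formula}
\Ext^n_A(M,A)\cong\Ext^n_R(M,R'),
\end{equation}
and $\idim(A_A)\le1$.
\end{prop}

\begin{proof}
The group $\Hom_R(A,R')$ of right $R$-linear maps is a right $A$-module by $(fg)(h)=f(gh)$ for $g,h\in A$. The map $\lambda\colon A\to R'$, $\lambda(r+xs)=s$, is right $R$-linear. So $g\mapsto\lambda g$ is a homomorphism of right $A$-modules $A\to\Hom_R(A,R')$. By \eqref{product}, the element $g=r+xs$ goes to the map
\[
r_1+xs_1\longmapsto sr_1+\theta(r)s_1 .
\]
By Lemma \ref{lem: overring},
\[
\Hom_R(A,R')=\Hom_R(R,R')\oplus\Hom_R(R',R')=R'\oplus R'.
\]
In these coordinates our homomorphism is $(r,s)\mapsto(s,\theta(r))$, which is bijective.

By adjunction, $\Hom_A(-,A)\cong\Hom_R(-,R')$. Since $A$ is projective as a right $R$-module, a projective resolution over $A$ is also one over $R$. This gives \eqref{ext formula}. The last claim holds because $R$ is hereditary.
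\end{proof}

\subsection{Computation of the residue}

\begin{prop}\label{prop: residue m}
The invisible simple right $A$-modules are exactly $S_0^1,\dots,S^1_{m-1}$. In particular $\idim(A_A)=1$, the order $A$ satisfies duality at infinity, and $\res(A)=m$.
\end{prop}

\begin{proof}
Let $S$ be a simple right module killed by $\pi_i$. The central element $\pi_i$ of $R$ acts invertibly on $D$, so $\Ext^*_R(S,D)=0$. By Lemma \ref{lem: basic} and \eqref{ext formula}, there are isomorphisms of abelian groups
\[
S^\vee\cong\Ext^1_R(S,R')\cong\Hom_R(S,D/R')\cong\Hom_R(S,R'/\pi_iR').
\]
The last one holds because the elements of $D/R'$ killed by $\pi_i$ form the submodule $\pi_i^{-1}R'/R'$. So $S$ is visible if and only if it embeds in the right $R$-module $R'/\pi_iR'$. We apply Lemma \ref{lem: local structure} to both $R$ and $R'$, in three cases.
\begin{enumerate}[label=(\roman*)]
\item Let $i<0$. Then $R'/\pi_iR'=M_2(\Delta_i)=R/\pi_iR$ contains $U_i$.
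\item Let $i\ge m$. Then $R'/\pi_iR'$ contains $w_iR'/w_i^2R'\cong R'/w_iR'\cong S_i^1\oplus S_i^2$.
\item Let $0\le i<m$. Then $R'/\pi_iR'=M_2(\Delta_i)$, and $R$ acts by right multiplication through $T_2(\Delta_i)$. A simple submodule is killed by $e_{12}$, so it consists of matrices whose first column is zero. These matrices form a submodule isomorphic to $S_i^2\oplus S_i^2$. Hence $S_i^2$ is visible and $S_i^1$ is not.
\end{enumerate}
Since some simple module is visible, $\idim(A_A)\ne0$. The remaining claims follow from Proposition \ref{prop: residue counts}.
\end{proof}

Theorem \ref{thm: criterion} now gives $\idim({}_AA)=\infty$. This can be checked independently, by a resolution in which the residue appears in every degree.

\begin{prop}\label{prop: direct}
For every $n\ge1$ there are isomorphisms of right $A$-modules
\[
\Ext^n_{A^{\op}}(A/Ax,A)\cong R'/R\cong S_0^1\oplus\cdots\oplus S^1_{m-1}.
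\]
\end{prop}

\begin{proof}
Right multiplication by $x$ sends $r+xs$ to $rx$. Its kernel $xR'$ equals its image $Rx=Ax$. So
\[
\cdots\xrightarrow{\ \cdot x\ }A\xrightarrow{\ \cdot x\ }A\longrightarrow A/Ax\longrightarrow0
\]
is a free resolution of left modules. Applying $\Hom_{A^{\op}}(-,A)$ turns the differentials into left multiplication by $x$, which sends $r+xs$ to $xr$. Its kernel is again $xR'$, but its image is only $xR$. The cohomology in each positive degree is therefore $xR'/xR\cong R'/R$.

By the definition of $R$, the maps $\rho_0,\dots,\rho_{m-1}$ embed $R'/R$ in $\bigoplus_{i=0}^{m-1}M_2(\Delta_i)/T_2(\Delta_i)$. The $i$-th summand is isomorphic to $S_i^1$, and $R'/R$ surjects onto it by Lemma \ref{lem: local structure}(ii). The summands are pairwise non-isomorphic simple modules, so the embedding is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: example}]
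Take the ring \eqref{the ring} and $N=A/Ax$, and combine Lemma \ref{lem: A is an order} with Propositions \ref{prop: residue m} and \ref{prop: direct}.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $A$ be the ring \eqref{the ring} with $m=1$. It is Noetherian, and $\idim(A_A)=1$ and $\idim({}_AA)=\infty$ by Theorem \ref{thm: example}.

Every prime ideal of $A$ contains the nilpotent ideal $xR'$. By Proposition \ref{prop: hereditary}, the prime factor rings of $A$ are thus $R$ and simple Artinian rings, and every nonzero one-sided ideal of $R$ contains a nonzero central element. So $A$ is fully bounded of classical Krull dimension one.

The module $A_A$ is essential in $Q$, and both $Q$ and $\partial A$ are injective right modules. Hence \eqref{boundary sequence} is the minimal injective resolution of $A_A$. Since $Q$ is flat, the same sequence shows that $\partial A$ has flat dimension at most one. This is the Auslander condition, and the case $d=1$ is proved.

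For $d>1$, let $t$ denote central variables $t_1,\dots,t_{d-1}$, and consider the Noetherian ring $B=A[t]$. The right $R$-module $A$ is finitely generated and projective, so Proposition \ref{prop: coinduced} gives $B\cong\Hom_{R[t]}(B,R'[t])$. The ring $R[t]$ has global dimension $d$, and the argument for \eqref{ext formula} shows that $\idim(B_B)\le d$. If $M$ is a right $A$-module on which the $t_j$ act by zero, Rees's lemma gives
\[
\Ext^{n+d-1}_B(M,B)\cong\Ext^n_A(M,A),
\]
and likewise for left modules. Taking for $M$ a visible simple module gives $\idim(B_B)=d$. Taking the left module $A/Ax$ gives $\idim({}_BB)=\infty$.
\end{proof}

\end{document}
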